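\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{con}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Uniform deviation of random matrices]{On the uniform deviation of random matrices with independent rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a matrix with independent centered Gaussian rows, acting from a space with modulus of convexity of power type 2 to $\ell_q^m$, $2\le q\le\infty$. We prove that, uniformly on the unit ball, $\|Zy\|_q$ differs from its mean by at most a multiple of the expected largest norm of a row. There is no logarithmic factor, and the rows may have arbitrary covariances.
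\end{abstract}
\maketitle

\section{Introduction and main results}

Gaussian matrices have long served in Banach Space Theory to construct operators and embeddings. When the entries are identically distributed, one knows much more than the operator norm. The inequalities of Gordon \cite{Gor} and Schechtman \cite{Sch} show that $\|Gy\|$ stays close to its mean for all $y$ in a given set at once, which is the mechanism behind Dvoretzky's theorem.

Once the variances differ, even the norm is hard to find. Let $G=(a_{ij}g_{ij})_{i\le m,j\le n}$, where the $g_{ij}$ are independent standard Gaussian variables. Write $\gamma_r\approx\sqrt r$ for the $L_r$-norm of $g_{11}$, and put
\[
D_1=\max_i\|(a_{ij})_j\|_p,\qquad D_2=\max_j\|(a_{ij})_i\|_q,\qquad D_3=\E\max_{i,j}|a_{ij}g_{ij}|.
\]
For $2\le p,q<\infty$, Gu\'edon, Hinrichs, Litvak and Prochno \cite{GHLP} proved that
\begin{equation}\label{eq:GHLP}
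\big(\E\|G:\ell_{p^*}^n\to\ell_q^m\|^q\big)^{1/q}\le 2^{1/q}\gamma_qD_2+Cp^{5/q}(\log m)^{1/q}\,[\gamma_pD_1+\gamma_qD_3],
\end{equation}
and conjectured that the expected norm is of order $D_1+D_2+D_3$. Lata{\l}a, van Handel and Youssef \cite{LvHY} confirmed this for $p=q=2$. Lata{\l}a and Strzelecka \cite{LS} did so in general, with a constant of order at most $(p\vee q)^{13/2}$. They also conjectured the sharp dependence on $p$ and $q$,
\begin{equation}\label{eq:LS}
\E\|G:\ell_{p^*}^n\to\ell_q^m\|\le C\Big(\sqrt{p\wedge\log(en)}\,D_1+\sqrt{q\wedge\log(em)}\,D_2+D_3\Big),
\end{equation}
for which Bednorz, Martynek and Meller \cite{BMM} have given a candidate proof. The remaining exponents are treated in \cite{APSS,PT}.

These dimension-free results concern only the supremum of $\|Gy\|_q$, and they need all entries to be independent. The proof of \eqref{eq:GHLP} rests on a more flexible inequality of Gu\'edon and Rudelson \cite{GR,GMPT}. It controls $\|Gy\|_q$ from both sides, needs only independent rows, and holds in uniformly convex spaces, but it contains the factor $\log m$. For Gaussian rows with arbitrary covariances, the bounds in \cite{BB,BBvH} lose at least a power of the logarithm already for the spectral norm; see also \cite{Str}. Sharp two-sided estimates for $q=2$ were found for identically distributed rows in \cite{KL} and for independent entries with $p=2$ in \cite{CHZ}.

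In this paper we remove the logarithm from the Gu\'edon--Rudelson inequality for Gaussian and subgaussian rows. We start with independent entries, denoting the rows of $G$ by $G_i$. Throughout, $c$ and $C$ are positive absolute constants.

\begin{theorem}\label{thm:entries}
For all $2\le p,q\le\infty$,
\[
\E\sup_{y\in B_{p^*}^n}\big|\,\|Gy\|_q-\E\|Gy\|_q\big|\le C\,\E\max_{i\le m}\|G_i\|_p .
\]
\end{theorem}

For finite $p,q$, Lemmas 3.1 and 3.2 of \cite{GHLP} give $\E\|Gy\|_q\le\gamma_qD_2$ on $B_{p^*}^n$ and $\E\max_i\|G_i\|_p\le2\gamma_pD_1+CD_3$. With Gaussian concentration, \eqref{eq:GHLP} therefore improves to
\[
\big(\E\|G:\ell_{p^*}^n\to\ell_q^m\|^q\big)^{1/q}\le\gamma_qD_2+C\big[\gamma_pD_1+D_3+\gamma_q\max_{i,j}|a_{ij}|\big].
\]
The bound \eqref{eq:LS} follows too, since $\|\cdot\|_r\le e\|\cdot\|_\infty$ on $\R^d$ for $r\ge\log d$.

Our main result allows any dependence within a row. Let $E=(\R^n,\|\cdot\|_E)$. Its dual is \emph{$2$-smooth with constant $\kappa$} if
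\begin{equation}\label{eq:smooth}
\|v+w\|_{E^*}^2+\|v-w\|_{E^*}^2\le2\|v\|_{E^*}^2+2\kappa^2\|w\|_{E^*}^2\qquad(v,w\in\R^n).
\end{equation}
Equivalently, $E$ has modulus of convexity of power type 2 with constant $\kappa$ in the sense of \cite{GHLP}. For $\ell_p$ and the Schatten class $S_p$, $p\ge2$, \eqref{eq:smooth} holds with $\kappa=\sqrt{p-1}$. For both facts see \cite{BCL}.

\begin{theorem}\label{thm:rows}
Let $E^*$ be $2$-smooth with constant $\kappa$, and let $Z$ be a matrix whose rows $Z_1,\dots,Z_m$ are independent centered Gaussian vectors. For all $2\le q\le\infty$,
\[
\E\sup_{y\in B_E}\big|\,\|Zy\|_q-\E\|Zy\|_q\big|\le C\kappa\,\E\max_{i\le m}\|Z_i\|_{E^*}.
\]
\end{theorem}

In particular, up to a factor $C\kappa$,
\[
\E\|Z:E\to\ell_q^m\|\approx\sup_{y\in B_E}\E\|Zy\|_q+\E\max_{i\le m}\|Z_i\|_{E^*},
\]
the lower bound being trivial. For $E=\ell_2^n$ and $q=2$, the min-max principle shows that the theorem locates every singular value of $Z$, including the smallest one.

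The next two theorems hold in both settings. In that of Theorem~\ref{thm:rows} put $M=\kappa\,\E\max_i\|Z_i\|_{E^*}$. In that of Theorem~\ref{thm:entries} put $E=\ell_{p^*}^n$, $Z=G$ and $M=\E\max_i\|G_i\|_p$. Let
\[
|y|_i=\big(\E\ip{Z_i}{y}^2\big)^{1/2},\qquad\sigma_i=\sup_{y\in B_E}|y|_i .
\]
A matrix $X$ with independent rows $X_i$ is \emph{dominated by $Z$} if $\E e^{\ip{X_i}{y}}\le e^{|y|_i^2/2}$ for all $i$ and all $y\in\R^n$.

\begin{theorem}\label{thm:subg}
Let $X$ be dominated by $Z$, let $2\le q\le s<\infty$, and put $D=M+\sqrt s\max_i\sigma_i$. With probability at least $1-e^{-s}$, every $y\in B_E$ satisfies
\begin{equation}\label{eq:GR}
\big|\,\|Xy\|_q^q-\E\|Xy\|_q^q\big|\le(CD)^q+(CD)^{q/2}\big(\E\|Zy\|_q^q\big)^{1/2}.
\end{equation}
\end{theorem}

For identically distributed Gaussian entries, the target norm may be arbitrary \cite{Sch}. Remark~\ref{rem:sharp} shows that this is false here, even for unconditional norms. We do obtain a Dvoretzky-type theorem for all symmetric norms at once. Let $\mathcal N$ be the set of norms $N\le\|\cdot\|_2$ on $\R^m$ that are invariant under permutations and sign changes of the coordinates.

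\begin{theorem}\label{thm:sym}
For every $0<\eps<1$,
\[
\E\sup_{N\in\mathcal N}\ \sup_{y\in B_E}\Big(\big|N(Zy)-\E N(Zy)\big|-\eps\,\E N(Zy)\Big)\le CM/\eps .
\]
\end{theorem}

We expect the following common strengthening of Theorems~\ref{thm:entries}, \ref{thm:rows} and~\ref{thm:sym}, but have not proved it.

\begin{con}
One has $\E\sup_{N\in\mathcal N}\sup_{y\in B_E}|N(Zy)-\E N(Zy)|\le CM$.
\end{con}

\begin{remark}\label{rem:sharp}
(i) Theorem~\ref{thm:entries} fails for $q<2$, as a single column with $a_{i1}=1$ shows. It also fails for $p<2=q$, as $a_{ij}=\delta_{ij}$ shows.

(ii) The factor $\kappa$ is optimal for $q=2$. On $(\R^r)^r$ put $\|y\|_E^2=\max_l\|y_l\|_2^2+\|y\|_2^2/r$, so that $\kappa\le\sqrt{2r}$. Let $Z_l$, $l\le r$, be standard Gaussian in the $l$-th block. Then $\E\max_l\|Z_l\|_{E^*}\le C\sqrt r$ and $\E\|Zy\|_2\le\sqrt r$ on $B_E$. The choice $y_l=Z_l/(\sqrt2\|Z_l\|_2)$ gives $\E\|Z:E\to\ell_2^r\|\ge cr$.

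(iii) Theorem~\ref{thm:sym} fails for unconditional norms, even when $p=2$. Index the rows by $(l,e,t)$, with $1\le l\le r$, $e\in\{0,1\}$ and $0\le t\le r$. Give each row one standard Gaussian entry, in a column called $0$ if $t=0$ and in a column called $(l,e)$ otherwise. Then $M\le C\sqrt{\log r}$. Put
\[
N(x)=(2r)^{-1/2}\sum_{l\le r}\max_{e}\big(|x_{l,e,0}|+\|(x_{l,e,t})_{t=1}^r\|_2\big)\le\|x\|_2 .
\]
For $e\in\{0,1\}^r$, let the unit vector $y^e$ equal $2^{-1/2}$ at $0$ and $(2r)^{-1/2}$ at each $(l,e_l)$. The mean of $N(Gy^e)$ does not depend on $e$ and is at most $C\sqrt r$. Now choose each $e_l$ to maximize the modulus of the entry in row $(l,e_l,0)$. This raises the mean of each summand by $\E\min\{(|g|-|g'|)_+/\sqrt2,\chi/\sqrt{2r}\}\ge c$, where $g,g'$ are standard Gaussian, $\chi^2$ is chi-square with $r$ degrees of freedom, and all three are independent. The deviation is thus at least $c\sqrt r$.
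\end{remark}

Several ingredients of the proof have a history. Lemma~\ref{lem:nets} bounds a squared chaining functional, as in \cite{Tal,GR,vH,BMM}. We prove it by a randomized mirror descent; descent is used to encode vectors also by Burstein, Iosevich and Krause \cite{BIK}. Sorting the rows by the scale at which an approximation detects them follows Haviv and Regev \cite{HR}. Stopping a chain and bounding the remainder in $\ell_2$ is familiar from empirical processes \cite{Men}. The step that lets us add up all scales without loss is Lemma~\ref{lem:dec}, which uses transportation to turn adaptively selected rows into a martingale.

\section{Notation and Preliminaries}

Constants may change from line to line. We write $x^*$ for the non-increasing rearrangement of $(|x_j|)_j$, $x_J$ for the restriction of $x$ to $J$, and $L_i=\log(ei)$. The norm of $E^*$ is denoted by $\|\cdot\|$. We realize the rows as $Z_i=\Sigma_i^{1/2}\eta_i$, with independent standard Gaussian vectors $\eta_i$. If $X$ is dominated by $Z$, then $\|\ip{X_i}{y}\|_{L_t}\le C\sqrt t\,|y|_i$ for $t\ge1$.

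We use Gaussian concentration in its usual forms \cite{BLM}. A $1$-Lipschitz function $f$ of a standard Gaussian vector $\eta$ satisfies $\Pro(|f-\E f|>t)\le2e^{-t^2/2}$. If $\Pro(\eta\in A)\ge1/2$, then $\Pro(\operatorname{dist}(\eta,A)>t)\le e^{-t^2/2}$. For $y\in B_E$, the map $(\eta_i)\mapsto Zy\in\ell_2^m$ is $\max_i\sigma_i$-Lipschitz. We also need \cite[Lemma 2.2]{GHLP}:
\begin{equation}\label{eq:max}
\E\max_i|x_ig_i|\approx\max_i\sqrt{L_i}\,x_i^* .
\end{equation}

The next theorem is Talagrand's transportation inequality \cite{T96}, with the coupling given by its inductive proof.

\begin{theorem}\label{thm:T2}
Let $\xi$ be a random vector in $\R^d$ whose density with respect to the standard Gaussian measure is at most $K$. There are functions $\tilde\xi_j$ of $\xi_1,\dots,\xi_j$ such that $\tilde\xi_j$ is standard Gaussian conditionally on $\xi_1,\dots,\xi_{j-1}$, and $\E\|\xi-\tilde\xi\|_2^2\le2\log K$.
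\end{theorem}

For a finite pseudometric space $(T,\rho)$, Talagrand's functionals are
\[
\Gamma_\alpha(T,\rho)=\inf\max_{t\in T}\sum_{l\ge0}2^{l/\alpha}\rho(t,T_l),
\]
the infimum being over $T_l\subset T$ with $|T_0|=1$ and $|T_l|\le2^{2^l}$. Part (a) below is the majorizing measure theorem \cite{Tal}, and part (b) is \cite[Theorem 3.5]{Dir}.

\begin{theorem}\label{thm:chain}
\textup{(a)} If $(V_t)$ is a centered Gaussian process and $\rho(t,t')=\|V_t-V_{t'}\|_{L_2}$, then $\Gamma_2(T,\rho)\le C\,\E\max_tV_t$.

\textup{(b)} Suppose that $\Pro\big(|U_t-U_{t'}|>\sqrt u\,\rho_2(t,t')+u\rho_1(t,t')\big)\le2e^{-u}$ for all $t,t'$ and $u>0$. Then for $u\ge1$, with probability at least $1-e^{-u}$,
\[
\max_{t,t'}|U_t-U_{t'}|\le C\big(\Gamma_2(T,\rho_2)+\Gamma_1(T,\rho_1)+\sqrt u\diam(T,\rho_2)+u\diam(T,\rho_1)\big).
\]
\end{theorem}

Consequently, if $X$ is dominated by $Z$, $(W_\theta)$ is a finite family of linear forms on matrices and $u\ge1$, then with probability at least $1-e^{-u}$,
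\begin{equation}\label{eq:comp}
\max_\theta W_\theta(X)\le C\Big(\E\max_\theta W_\theta(Z)+\sqrt u\max_\theta\|W_\theta(Z)\|_{L_2}\Big).
\end{equation}

\section{Proof of the main results}

The geometry of $E$ enters through one property. We call $Z$ \emph{$D$-smooth} if there is a convex differentiable function $\Psi:\R^n\to\R$ such that, for all $i\le m$, $v,h\in\R^n$ and $\lambda\in\R$,
\begin{gather}
\Psi(v)\ge\|v\|,\qquad\Psi(0)\le D,\tag{P1}\\
\E\Psi(v+\lambda Z_i)\le\Psi(v)+D\lambda^2,\tag{P2}\\
\Psi(v+\Sigma_i^{1/2}h)\le\Psi(v)+\ip{\nabla\Psi(v)}{\Sigma_i^{1/2}h}+D\|h\|_2^2/L_i.\tag{P3}
\end{gather}
This property is preserved if we increase $D$ or replace some rows by zero. Using $t\Psi(\cdot/t)$, we see that $tZ$ is then $tD$-smooth. Adding (P3) at $v=0$ for $\pm h$ with $\|h\|_2^2=L_i$, and using (P2) at $v=0$, we get
\begin{equation}\label{eq:basic}
\sigma_i\le2D/\sqrt{L_i},\qquad\E\|Z_i\|\le2D .
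\end{equation}
By concentration and the union bound, it follows that $\E\max_i\|Z_i\|\le CD$.

\begin{lem}\label{lem:pot}
In both settings, $Z$ is $CM$-smooth after a permutation of its rows.
\end{lem}

\begin{proof}
Order the rows so that $\sigma_i$ is non-increasing. Testing each row on a vector attaining $\sigma_i$ and using \eqref{eq:max}, we get $\sigma_i\sqrt{L_i}\le C\,\E\max_l\|Z_l\|$.

In the setting of Theorem~\ref{thm:rows}, take $D=CM$ and $\Psi(v)=(D^2+\|v\|^2)/(2D)$. Then (P1) is clear. By \eqref{eq:smooth} and symmetry,
\[
\E\|v+\lambda Z_i\|^2\le\|v\|^2+\kappa^2\lambda^2\E\|Z_i\|^2\le\|v\|^2+CM^2\lambda^2,
\]
which gives (P2). By \eqref{eq:smooth} and convexity, $\Psi$ is differentiable and $\Psi(v+w)\le\Psi(v)+\ip{\nabla\Psi(v)}{w}+\kappa^2\|w\|^2/D$. This gives (P3).

In the setting of Theorem~\ref{thm:entries}, assume $M=1$. By \eqref{eq:max} we may order the columns so that $|a_{ij}|\le C/\sqrt{L_j}$. Split $v=(v',v'')$, where $v'$ consists of the coordinates $j\le e^p$ and $v''$ may be empty. Let $\omega=(g_j/\sqrt{L_j})_{j\le e^p}$ be independent of $G$, so that $\E\|\omega\|_\infty\le C$. Put
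\[
\Psi_0(v)=e\,\E\|v'+\omega\|_\infty+\tfrac12\|v''\|_p^2+\tfrac12 .
\]
Then $\Psi_0\ge\|\cdot\|_p$ and $\Psi_0(0)\le C$. The covariance of $\omega+\lambda G_i'$ is dominated by that of $(1+C\lambda^2)\omega$. Hence, by Jensen's inequality,
\[
\E\|v'+\lambda G_i'+\omega\|_\infty\le\E\|v'+(1+C\lambda^2)\omega\|_\infty\le\E\|v'+\omega\|_\infty+C\lambda^2 .
\]
The hypercontractive inequality $\|x+tg\|_{L_p}^2\le x^2+(p-1)t^2$ and the triangle inequality in $\ell_{p/2}$ give
\[
\E\|v''+\lambda G_i''\|_p^2\le\|v''\|_p^2+p\lambda^2\|(a_{ij})_{j>e^p}\|_p^2 .
\]
Moreover, by concentration,
\[
\sqrt p\,\|(a_{ij})_{j>e^p}\|_p\le C\big(\E\|G_i''\|_p^p\big)^{1/p}\le C\,\E\|G_i\|_p+C\sqrt p\max_{j>e^p}|a_{ij}|\le C .
\]
So $\Psi_0$ satisfies (P2) with $D=C$. Finally, let
\[
\Psi(v)=\tfrac12+\min_w\big(\Psi_0(w)+\tfrac12\|v-w\|_2^2\big).
\]
This function is convex, and its gradient is $1$-Lipschitz in $\ell_2$. It inherits (P1), because $\|\cdot\|_p\le\|\cdot\|_2$. It inherits (P2) by translating the minimizer by $\lambda G_i$. Since $\|\Sigma_i^{1/2}h\|_2\le\max_j|a_{ij}|\,\|h\|_2=\sigma_i\|h\|_2$, it also satisfies (P3).
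\end{proof}

In Lemmas~\ref{lem:nets}--\ref{lem:shell} we assume that
\begin{equation}\label{eq:stand}
Z\text{ is $1$-smooth},\qquad X\text{ is dominated by }Z,\qquad s\ge1,\qquad\max_i\sigma_i\le2/\sqrt s .
\end{equation}
Applying \eqref{eq:comp} to the $i$-th row with $u=s+2L_i$, we find an absolute constant $C_0\ge6$ with
\begin{equation}\label{eq:rowmax}
\Pro\big(\max_i\|X_i\|>C_0\big)\le e^{-s}.
\end{equation}
We fix a finite set $T\subset B_E$ containing $0$. No constant depends on $T$, so our final inequalities extend to infinite sets by continuity. Let $k_0$ be the largest integer with $2^{-k_0}\ge2/\sqrt s$; thus $4^{-k_0}\le16/s$. The index $k$ always satisfies $k\ge k_0$.

\begin{lem}\label{lem:nets}
There are nested partitions $\mathcal P_k$ of $T$ and, for $y\in T$, points $y_k\in T$ and numbers $H_k(y)\ge k-k_0+1$, both depending only on the cell $P_k(y)\in\mathcal P_k$ of $y$, such that
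\[
\max_i|y-y_k|_i\le2^{-k},\qquad\sum_k\sum_{P\in\mathcal P_k}e^{-H_k(P)}\le1,\qquad\sum_k4^{-k}H_k(y)\le C .
\]
\end{lem}

\begin{proof}
Put $\delta_k=2^{-k-1}$, and let $B(y,\delta)$ denote the closed balls of the seminorm $\max_i|\cdot|_i$ in $\R^n$. Fix $y\in T$. We run a random walk $v$, starting from $0$, in stages $k=k_0,k_0+1,\dots$. Let $\Delta=y-\nabla\Psi(v)$. Stage $k$ ends as soon as $\max_i|\Delta|_i\le\delta_k$. Otherwise we take the first $i$ with $|\Delta|_i>\delta_k$, put $h=\Sigma_i^{1/2}\Delta/|\Delta|_i$, draw $\omega\sim N(\sqrt{L_i}\,h,I)$, and make the step
\begin{equation}\label{eq:step}
v\longmapsto v+\lambda\Sigma_i^{1/2}\omega,\qquad\lambda=\delta_k\sqrt{L_i}/4 .
\end{equation}
By (P1), the potential $\Psi(v)-\ip vy$ is non-negative and initially at most $1$. By (P2) followed by (P3), its conditional mean change in a step is at most
\[
-\lambda\sqrt{L_i}\,|\Delta|_i+2\lambda^2\le-\delta_k^2L_i/8 .
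\]
Let $\Lambda_k$ be the sum of the $L_i$ over the steps of stage $k$. We conclude that $\sum_k\delta_k^2\,\E\Lambda_k\le8$. In particular, every stage ends almost surely.

Consider also a reference walk, which does not depend on $y$. At each turn it chooses $i$ with probability $1/(2i(i+1))$ and makes the step \eqref{eq:step} with $\omega\sim N(0,I)$. With the remaining probability, which is at least $1/2$, it ends the stage. Compare the laws of the two records of choices up to the end of stage $k$. A step contributes $\log(2i(i+1))+L_i/2\le3L_i$ to the relative entropy of the first law with respect to the second. The end of a stage contributes at most $1$. So this relative entropy is at most
\[
R_k(y)=k-k_0+1+3\sum_{j\le k}\E\Lambda_j,\qquad\text{and}\qquad\sum_k4^{-k}R_k(y)\le C .
\]
Let $\mu_k$ be the law of $\nabla\Psi(v)$ at the end of stage $k$ of the reference walk. For the first walk this point lies in $B(y,\delta_k)$ almost surely. Hence $\mu_k(B(y,\delta_k))\ge e^{-R_k(y)}$.

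Fix $k$. For $l=1,2,\dots$, choose an unlabelled point $t_l\in T$ maximizing $\mu_k(B(t_l,\delta_k))$, and give the label $l$ to all unlabelled points of $T\cap B(t_l,2\delta_k)$. The balls $B(t_l,\delta_k)$ are disjoint and have non-increasing measures. So the label $l_k(y)$ of $y$ is at most $1/\mu_k(B(y,\delta_k))\le e^{R_k(y)}$. Let $y_k=t_{l_k(y)}$, let $\mathcal P_k$ be generated by $l_{k_0},\dots,l_k$, and put $H_k=\sum_{j=k_0}^k2\log(2l_j)$. The claims follow, since $\sum_l(2l)^{-2}<1/2$.
\end{proof}

Let $J_k(y)$ be the set of rows $i$ for which $k$ is the first level with $|y_k|_i>2\cdot2^{-k}$. This set depends only on $P_k(y)$, and it is empty for $k=k_0$. The sets $J_k(y)$ partition $\{i:|y|_i>0\}$, and
\begin{equation}\label{eq:level}
2^{-k}<|y|_i\le6\cdot2^{-k}\qquad(i\in J_k(y)).
\end{equation}
For the remaining rows, $\ip{X_i}{y}=0$ almost surely. Since $T$ is finite, only finitely many levels occur.

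\begin{lem}\label{lem:dec}
Let $\Theta$ be a finite set with finitely many nested partitions $\mathcal Q_k$, and let $0<\eps_k\le6\cdot2^{-k_0}$. To each $\theta\in\Theta$ attach $y\in B_E$, together with $z_k\in\R^n$, $b_k\in\R^m$ and $h_k\ge0$ that depend only on the cell of $\theta$ in $\mathcal Q_k$. Assume that $\sum_{Q\in\mathcal Q_k}e^{-h_k(Q)}\le1$ for each $k$. Assume also that, for each $\theta$, the $b_k$ have disjoint supports and $|y-z_k|_i\le\eps_k$ for $i\in\supp b_k$. Put
\[
W_\theta(X)=\sum_k\sum_ib_{k,i}\ip{X_i}{y-z_k},\qquad c_\theta=1+\sum_k\big(\|b_k\|_2^2+\eps_k^2h_k\big).
\]
Then $\E\max_\theta(W_\theta(Z)-2c_\theta)\le0$. Moreover, with probability at least $1-e^{-s}$, one has $W_\theta(X)\le Cc_\theta$ for all $\theta$.
\end{lem}

\begin{proof}
Let $\theta$ be a random maximizer of $W_\theta(Z)-2c_\theta$. Let $Q_k$ be its cell in $\mathcal Q_k$, and $S_k=\supp b_k$. Conditionally on $Q_k=Q$, the sets $S_j$, $j\le k$, are fixed. The vector formed by the blocks $(\eta_i)_{i\in S_j}$, $j\le k$, in this order, then has density at most $1/\Pro(Q_k=Q)$ with respect to the Gaussian measure. Apply Theorem~\ref{thm:T2} to it, and keep only the last block $(\tilde\eta_i)_{i\in S_k}$ of the result. This block is standard Gaussian conditionally on
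\[
\mathcal G_k=\sigma\big(Q_k,\ (\eta_i)_{i\in S_j},\ j<k\big).
\]
By the Gibbs inequality,
\begin{equation}\label{eq:shift}
\E\sum_{i\in S_k}\|\eta_i-\tilde\eta_i\|_2^2\le2\sum_Q\Pro(Q_k=Q)\log\frac1{\Pro(Q_k=Q)}\le2\,\E h_k .
\end{equation}

Put $Y_k=\sum_{i\in S_k}b_{k,i}\Sigma_i^{1/2}\tilde\eta_i$. The vectors $z_k$, $b_k$ and $Y_j$, $j<k$, are $\mathcal G_k$-measurable. Thus $\E\ip{Y_k}{z_k}=0$, and (P1) and repeated use of (P2) give
\[
\E\sum_k\ip{Y_k}{y-z_k}=\E\Big\langle\sum_kY_k,y\Big\rangle\le\E\Psi\Big(\sum_kY_k\Big)\le1+\E\sum_k\|b_k\|_2^2 .
\]
On the other hand,
\[
W_\theta(Z)-\sum_k\ip{Y_k}{y-z_k}\le\sum_k\sum_{i\in S_k}|b_{k,i}|\,\eps_k\|\eta_i-\tilde\eta_i\|_2 .
\]
By \eqref{eq:shift}, the right side has mean at most $\E\sum_k(\|b_k\|_2^2+\eps_k^2h_k/2)$. This proves the first claim.

For $j\ge0$, consider the $\theta$ with $2^j\le c_\theta<2^{j+1}$. By the first claim, the expected maximum of $W_\theta(Z)$ over them is at most $2^{j+2}$. The variances are at most $C2^j/s$. Apply \eqref{eq:comp} with $u=2^{j+1}s$ and sum over $j$.
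\end{proof}

For an integer $\tau\ge0$, put $\pi_i(y)=y_{k+\tau}$ if $i\in J_k(y)$, and $\pi_i(y)=0$ if $|y|_i=0$. Let $X^\tau y=(\ip{X_i}{\pi_i(y)})_{i\le m}$. Thus every row sees its own approximation of $y$, and $|y-\pi_i(y)|_i\le2^{-\tau}|y|_i$. Let $\beta(y)\in\R^m$ be the vector whose coordinates on $J_k(y)$ are $2^{-k}\sqrt{\log(e|J_k(y)|/j)}$, $1\le j\le|J_k(y)|$, and which vanishes elsewhere.

\begin{lem}\label{lem:res}
Fix $\tau\ge0$. With probability at least $1-2e^{-s}$, for every $y\in T$ one can write $Xy-X^\tau y=v'+v''$ and $Xy=w'+w''$, where $\|v'\|_2,\|w'\|_2\le C$ and, for all $N\in\mathcal N$,
\[
N(v'')\le C2^{-\tau}N(\beta(y)),\qquad N(w'')\le CN(\beta(y)).
\]
\end{lem}

\begin{proof}
Let $v=Xy-X^\tau y$, $\eps_k=2^{-k-\tau}$ and $m_k=|J_k(y)|$. We use Lemma~\ref{lem:dec} with $\theta=(y,(\nu_k)_k)$, where $\nu_k\in\mathbb Z^{J_k(y)}$. To keep $\Theta$ finite, we first bound the entries of $\nu_k$ and afterwards let the bound tend to infinity. Let $\mathcal Q_k$ be generated by $P_{k+\tau}(y)$ and the $\nu_j$, $j\le k$. With $t_j=|\supp\nu_j|$, set
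\[
z_k=y_{k+\tau},\quad b_k=\eps_k\nu_k,\quad h_k=H_{k+\tau}(y)+\sum_{j\le k}\Big(1+2\|\nu_j\|_2^2+t_j\log\frac{em_j}{t_j}\Big),
\]
the last term being $0$ if $t_j=0$. The condition on $h_k$ holds because $\binom{m_j}{t}\le(em_j/t)^t$ and $\sum_{l\ne0}e^{-2l^2}<1/2$. Since $\eps_k$ is geometric and $\sum_k\eps_k^2H_{k+\tau}\le C$, we obtain, with probability at least $1-e^{-s}$ and for all $\theta$,
\begin{equation}\label{eq:test}
\sum_k\eps_k\ip{\nu_k}{v_{J_k}}\le C_1\Big(1+\sum_k\eps_k^2\Big(\|\nu_k\|_2^2+t_k\log\frac{em_k}{t_k}\Big)\Big).
\end{equation}

Let $K=10C_1$. Let $t_k$ be the largest $j$ with $(v_{J_k})_j^*\ge K\eps_k\sqrt{\log(em_k/j)}$, or $0$ if there is none. Let $v'$ retain the $t_k$ largest coordinates, in modulus, of each $v_{J_k}$. On these coordinates take $\nu_{k,i}=\operatorname{sgn}(v_i)\lceil|v_i|/(K\eps_k)\rceil$, and take $\nu_{k,i}=0$ on the others. On the retained coordinates $|v_i|/K\le\eps_k|\nu_{k,i}|\le2|v_i|/K$. So \eqref{eq:test} yields
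\[
\|v'\|_2^2/K\le C_1\big(1+5\|v'\|_2^2/K^2\big),
\]
that is, $\|v'\|_2^2\le20C_1^2$. By the maximality of $t_k$, the vector $v''=v-v'$ satisfies $(v''_{J_k})_j^*\le K\eps_k\sqrt{\log(em_k/j)}$ for all $j$. This gives the bound on $N(v'')$.

For $Xy$, repeat the argument with $\tau=0$, $z_k=0$ and $\eps_k=6\cdot2^{-k}$, which is allowed by \eqref{eq:level}.
\end{proof}

Write $R(y)=(\E\|Zy\|_q^q)^{1/q}=\gamma_q\|(|y|_i)_i\|_q$. By \eqref{eq:level} and the estimate $\int_0^1\log^{q/2}(e/t)\,dt\le(C\sqrt q)^q$, we have $\|\beta(y)\|_q\le CR(y)$.

\begin{lem}\label{lem:shell}
Let $2\le q\le s$, and suppose that $R(y)^q\le4^\tau$ on $T$. With probability at least $1-4e^{-s}$,
\[
\max_{y\in T}\big|\,\|Xy\|_q^q-\E\|Xy\|_q^q\big|\le C^q2^\tau .
\]
\end{lem}

\begin{proof}
\emph{Step 1: passing to $X^\tau y$.} Work on the events provided by \eqref{eq:rowmax} and Lemma~\ref{lem:res}. The vector $\zeta=|Xy|+|X^\tau y|$ satisfies $\|\zeta\|_\infty\le2C_0$ and $\|\zeta\|_q\le C4^{\tau/q}$. Hence
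\begin{align*}
\big|\,\|Xy\|_q^q-\|X^\tau y\|_q^q\big|&\le q\sum_i\zeta_i^{q-1}(|v_i'|+|v_i''|)\\
&\le q\|\zeta\|_\infty^{q/2-1}\|\zeta\|_q^{q/2}\|v'\|_2+q\|\zeta\|_q^{q-1}\|v''\|_q\le C^q2^\tau .
\end{align*}
By H\"older's inequality, the two expectations differ by at most
\[
C^q2^{-\tau}\sum_i(\sqrt q\,|y|_i)^q\le C^q2^\tau .
\]

Let $\phi(t)=t^2\min(|t|,C_0)^{q-2}$ and $f_i(y)=\phi(\ip{X_i}{\pi_i(y)})$. On our event, $\|X^\tau y\|_q^q=\sum_if_i(y)$. By the Cauchy--Schwarz inequality, \eqref{eq:basic} and $\sqrt q\,\sigma_i\le2$, the expectations of these two quantities differ by at most
\[
\sum_i(C\sqrt q\,\sigma_i)^qe^{-C_0^2/(4\sigma_i^2)}\le C^q\sum_ie^{-2L_i}\le C^q .
\]
It remains to show that the process $U_y=\sum_i(f_i(y)-\E f_i(y))$, for which $U_0=0$, is bounded by $C^q2^\tau$ with probability at least $1-e^{-s}$.

\emph{Step 2: increments.} Fix $y,y'\in T$, and put
\[
r_i=|\pi_i(y)|_i+|\pi_i(y')|_i,\qquad\delta_i=|\pi_i(y)-\pi_i(y')|_i,\qquad F_i=f_i(y)-f_i(y').
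\]
Since $|\phi'(t)|\le q|t|\min(|t|,C_0)^{q-2}$, H\"older's inequality gives
\[
\|F_i\|_{L_4}\le C^q(\sqrt q\,r_i)^{q-1}\delta_i,\qquad\|F_i\|_{L_t}\le C^q\,t\,r_i\delta_i\quad(t\ge1).
\]
For integers $l\ge3$ we have $\E|F_i|^l\le\|F_i\|_{L_4}^2\|F_i\|_{L_{2l-4}}^{l-2}$. So Bernstein's inequality \cite[Theorem 2.10]{BLM} applies and gives
\begin{equation}\label{eq:bern}
\Pro\big(|U_y-U_{y'}|>C^q(\sqrt u\,d_2+u\,d_1)\big)\le2e^{-u},
\end{equation}
where $d_1=\max_ir_i\delta_i$ and $d_2^2=\sum_i(\sqrt q\,r_i)^{2q-2}\delta_i^2$.

Let $j=j(y,y')$ be the first level with $P_j(y)\ne P_j(y')$, or $\infty$ if there is none. Then $\max_i|y-y'|_i\le4\cdot2^{-j}$. For $k<j$ we have $y_k=y_k'$ and $J_k(y)=J_k(y')$.

\emph{Step 3: the quantity $d_1$.} If $\delta_i\ne0$, then $i$ lies in no $J_k(y)$ or $J_k(y')$ with $k+\tau<j$. Therefore $r_i\le14\cdot2^{\tau-j}$ and $\delta_i\le6\cdot2^{-j}$. So $d_1\le C\rho_1(y,y')$, where $\rho_1(y,y')=2^\tau4^{-j(y,y')}$ is a pseudometric of diameter at most $C2^\tau/s$.

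Let $T_l$ consist of $0$ and one point from each cell $P\in\mathcal P_k$, $k\ge k_0$, with $H_k(P)\le2^{l-1}$. By Lemma~\ref{lem:nets}, $|T_0|=1$ and $|T_l|\le2^{2^l}$. If $k$ is the first level with $H_k(y)>2^{l-1}$, then $\rho_1(y,T_l)\le2^\tau4^{-k}$. Thus
\[
\Gamma_1(T,\rho_1)\le\max_y\,2^\tau\sum_k4^{-k}\cdot4H_k(y)\le C2^\tau .
\]

\emph{Step 4: the quantity $d_2$.} Put $\alpha_k=(\sqrt q\,2^{-k})^{q-1}$. Since $\sqrt q\,|y|_i\le2$, we have
\[
\sum_k\alpha_k^2|J_k(y)|\le\sum_i(\sqrt q\,|y|_i)^{2q-2}\le A^2,\qquad\text{with }A=C^q2^\tau .
\]
Take standard Gaussian variables $g_{k,P}$, independent of each other and of $Z$, and consider
\[
V_y=\sum_k\alpha_k\sum_{i\in J_k(y)}\ip{Z_i}{y_{k+\tau}-y_k}+\sum_k2^{-k}\alpha_k|J_k(y)|^{1/2}g_{k,P_k(y)} .
\]
The pseudometric $\rho_2(y,y')=\|V_y-V_{y'}\|_{L_2}$ has diameter at most $CA/\sqrt s$. By independence,
\[
\rho_2(y,y')^2\ge\sum_{k<j}\alpha_k^2\sum_{i\in J_k(y)}\delta_i^2+\sum_{k\ge j}4^{-k}\alpha_k^2\big(|J_k(y)|+|J_k(y')|\big).
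\]
For $i\in J_k(y)$ with $k<j$ we have $r_i\le14\cdot2^{-k}$. For the other rows we use $\delta_i\le r_i\le2|y|_i+2|y'|_i$ and \eqref{eq:level}. This gives $d_2\le C^q\rho_2(y,y')$.

Write $y_{k+\tau}-y_k=(y-y_k)-(y-y_{k+\tau})$. We apply Lemma~\ref{lem:dec} twice, with $\Theta=T$, $b_k=\pm A^{-1}\alpha_k\mathbf 1_{J_k(y)}$ and
\[
(\mathcal Q_k,z_k,h_k,\eps_k)=(\mathcal P_{k+t},\,y_{k+t},\,H_{k+t},\,2^{-k-t}),\qquad t\in\{0,\tau\}.
\]
In both cases $c_\theta\le C$, so the first sum in $V_y$ has expected maximum at most $CA$. Next, let $S=\sup_{k,P}(g_{k,P}^2/4-H_k(P))_+$. By Lemma~\ref{lem:nets}, $\E e^S\le1+\sqrt2$. The second sum in $V_y$ is at most $2A(\sum_k4^{-k}(H_k(y)+S))^{1/2}$, and so it also has expected maximum at most $CA$. Theorem~\ref{thm:chain}(a) now gives $\Gamma_2(T,\rho_2)\le CA$.

We conclude by \eqref{eq:bern} and Theorem~\ref{thm:chain}(b) with $u=s$.
\end{proof}

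We can now prove the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:subg}]
By Lemma~\ref{lem:pot}, it is enough to prove \eqref{eq:GR} whenever $Z$ is $D$-smooth and $\sqrt s\max_i\sigma_i\le2D$. Rescale so that $D=1/3$. By \eqref{eq:basic}, $4/\sigma_i^2\ge9\max(s,L_i)$.

For each integer $\tau\ge0$, replace the first $2^\tau$ rows of $X$ and $Z$ by zero. The new matrices satisfy \eqref{eq:stand} with $3s+3\tau$ in place of $s$. Apply Lemma~\ref{lem:shell} to them, on finite subsets of $\{y\in B_E:R(y)^q\le4^\tau\}$. If $\max_i\|X_i\|\le C_0$, the deleted rows contribute at most $C^q2^\tau$ to $\|Xy\|_q^q$. They contribute at most the same amount to its mean. Using \eqref{eq:rowmax} with $3s$, we see that outside an event of probability
\[
e^{-3s}+\sum_{\tau\ge0}4e^{-3s-3\tau}\le e^{-s},
\]
the left side of \eqref{eq:GR} is at most $C^q2^\tau$ whenever $R(y)^q\le4^\tau$. The least such $\tau$ satisfies $2^\tau\le1+2R(y)^{q/2}$.
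\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:entries} and~\ref{thm:rows}]
By Lemma~\ref{lem:pot}, $Z$ is $D$-smooth with $D=CM$. Replacing the rows $i\le e^q$ by zero changes $\|Zy\|_q$ by at most $e\max_i\|Z_i\|$, which has mean at most $CD$. This settles $q=\infty$. For $q<\infty$ it allows us, by \eqref{eq:basic}, to assume that $\sqrt q\max_i\sigma_i\le2D$.

By the previous proof with $X=Z$ and $s=q$, \eqref{eq:GR} holds with probability at least $1/2$. For non-negative numbers, $|a^2-b^2|\le f^2+fb$ implies $|a-b|\le2f$. On that event we therefore have, for all $y\in B_E$,
\[
\big|\,\|Zy\|_q-R(y)\big|\le\big|\,\|Zy\|_q^{q/2}-R(y)^{q/2}\big|^{2/q}\le CD .
\]
By concentration, $|R(y)-\E\|Zy\|_q|\le C\sqrt q\max_i\sigma_i\le CD$. Thus the supremum in the theorems is at most $CD$ with probability at least $1/2$. It is a $2D$-Lipschitz function of $(\eta_i)$, so its mean is at most $CD$ as well.
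\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Rescale so that $Z$ is $1/2$-smooth. Then \eqref{eq:stand} holds with $X=Z$ and $s=4$. Write $x\prec x'$ if $\sum_{j\le l}x_j^*\le\sum_{j\le l}x_j'^*$ for all $l$. If this relation holds on each block of a partition of the coordinates, then $N(x)\le N(x')$ for all $N\in\mathcal N$.

Fix $\tau\ge0$. For $y\in T$ and $N\in\mathcal N$, put $F=\E N(Zy)$ and $m_k=|J_k(y)|$. Split $J_k(y)$ into $l$ almost equal parts and apply \eqref{eq:max} to each. This shows that the $l$ largest moduli in $(Zy)_{J_k}$ have expected sum at least $c2^{-k}l\sqrt{\log(em_k/l)}$. Hence $\beta(y)_{J_k}\prec C\,\E[((Zy)_{J_k})^*]$, and Jensen's inequality gives $N(\beta(y))\le CF$. On the event of Lemma~\ref{lem:res} we thus have
\begin{equation}\label{eq:sym1}
N(Zy-Z^\tau y)\le C+C2^{-\tau}F .
\end{equation}
By the contraction principle, also $\E N(Zy-Z^\tau y)\le2^{-\tau}F$.

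The block $\xi^k=(Z^\tau y)_{J_k}$ depends on $y$ only through $P_{k+\tau}(y)$. Its coordinates are independent Gaussian variables with standard deviations at most $7\cdot2^{-k}$. Let $\mu^k=\E[(\xi^k)^*]$, and let $\mathcal A_k$ be the set of $x\in\R^{J_k}$ with
\[
\Big|\sum_{j\le l}(x_j^*-\mu_j^k)\Big|\le C_2\,2^{-k}l^{2/3}\qquad\text{for all }l\le m_k .
\]
The sum of the $l$ largest moduli is $\sqrt l$-Lipschitz. So $\Pro(\xi^k\in\mathcal A_k)\ge1/2$ if the absolute constant $C_2$ is large. Let $\Delta_k$ be the Euclidean distance from $\xi^k$ to $\mathcal A_k$. By concentration, $\E\sum_k\Delta_k^2\le C$. By concentration and the union bound, with probability at least $1-e^{-4}$ we have $\Delta_k^2\le C4^{-k}(H_{k+\tau}(y)+4)$ for all $k$ and $y$. In that case $\sum_k\Delta_k^2\le C4^\tau$.

Put $\vartheta^k_j=C_22^{-k}j^{-1/3}$. Every $x\in\mathcal A_k$ satisfies $x\prec\mu^k+\vartheta^k$ and $\mu^k\prec x^*+\vartheta^k$. Let $\mu,\vartheta\in\R^m$ have the blocks $\mu^k,\vartheta^k$ and vanish elsewhere. Since $j^{-1/3}\le2^{-\tau}+j^{-1/3}\mathbf 1_{\{j\le8^\tau\}}$, we get $N(\vartheta)\le C2^{-\tau}N(\beta(y))+C2^{\tau/2}$. Therefore
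\begin{equation}\label{eq:sym2}
|N(Z^\tau y)-N(\mu)|\le\Big(\sum_k\Delta_k^2\Big)^{1/2}+C2^{-\tau}F+C2^{\tau/2}.
\end{equation}

Taking expectations in \eqref{eq:sym2} gives $|F-N(\mu)|\le C2^{-\tau}F+C2^{\tau/2}$. Combining this with \eqref{eq:sym1} and \eqref{eq:sym2}, we find that with probability at least $1-3e^{-4}$,
\[
|N(Zy)-F|\le C2^{-\tau}F+C2^\tau\qquad\text{for all }y\in T\text{ and }N\in\mathcal N .
\]
Choose the least $\tau$ with $C2^{-\tau}\le\eps$. The supremum in the theorem is a $1$-Lipschitz function of $(\eta_i)$, so concentration turns this into the bound on its mean.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APSS} R.~Adamczak, J.~Prochno, M.~Strzelecka and M.~Strzelecki, \emph{Norms of structured random matrices}, Math. Ann. 388 (2024).

\bibitem{BCL} K.~Ball, E.~Carlen and E.~Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. 115 (1994).

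\bibitem{BB} A.~Bandeira and M.~Boedihardjo, \emph{The spectral norm of Gaussian matrices with correlated entries}, arXiv:2104.02662.

\bibitem{BBvH} A.~Bandeira, M.~Boedihardjo and R.~van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).

\bibitem{BMM} W.~Bednorz, R.~Martynek and R.~Meller, \emph{A candidate proof of the sharp Lata{\l}a--Strzelecka Gaussian matrix bound}, arXiv:2609.22927.

\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{BIK} W.~Burstein, A.~Iosevich and B.~Krause, \emph{Fourier ratio and restricted isometry via entropic descent}, arXiv:2609.22568.

\bibitem{CHZ} T.~Cai, R.~Han and A.~Zhang, \emph{On the non-asymptotic concentration of heteroskedastic Wishart-type matrix}, Electron. J. Probab. 27 (2022).

\bibitem{Dir} S.~Dirksen, \emph{Tail bounds via generic chaining}, Electron. J. Probab. 20 (2015).

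\bibitem{Gor} Y.~Gordon, \emph{Some inequalities for Gaussian processes and applications}, Israel J. Math. 50 (1985).

\bibitem{GHLP} O.~Gu\'edon, A.~Hinrichs, A.~E.~Litvak and J.~Prochno, \emph{On the expectation of operator norms of random matrices}, Lecture Notes in Math. 2169 (2017); arXiv:1603.02401.

\bibitem{GMPT} O.~Gu\'edon, S.~Mendelson, A.~Pajor and N.~Tomczak-Jaegermann, \emph{Majorizing measures and proportional subsets of bounded orthonormal systems}, Rev. Mat. Iberoam. 24 (2008).

\bibitem{GR} O.~Gu\'edon and M.~Rudelson, \emph{$L_p$-moments of random vectors via majorizing measures}, Adv. Math. 208 (2007).

\bibitem{vH} R.~van Handel, \emph{Chaining, interpolation and convexity II: the contraction principle}, Ann. Probab. 46 (2018).

\bibitem{HR} I.~Haviv and O.~Regev, \emph{The restricted isometry property of subsampled Fourier matrices}, Lecture Notes in Math. 2169 (2017).

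\bibitem{KL} V.~Koltchinskii and K.~Lounici, \emph{Concentration inequalities and moment bounds for sample covariance operators}, Bernoulli 23 (2017).

\bibitem{LvHY} R.~Lata{\l}a, R.~van Handel and P.~Youssef, \emph{The dimension-free structure of nonhomogeneous random matrices}, Invent. Math. 214 (2018).

\bibitem{LS} R.~Lata{\l}a and M.~Strzelecka, \emph{Operator $\ell_p\to\ell_q$ norms of Gaussian matrices}, arXiv:2502.02186.

\bibitem{Men} S.~Mendelson, \emph{Upper bounds on product and multiplier empirical processes}, Stochastic Process. Appl. 126 (2016).

\bibitem{PT} D.~M.~Pellegrino and E.~V.~Teixeira, \emph{The Adamczak--Prochno--Strzelecka--Strzelecki conjectures and a probabilistic Pitt theorem}, arXiv:2611.40095.

\bibitem{Sch} G.~Schechtman, \emph{Two observations regarding embedding subsets of Euclidean spaces in normed spaces}, Adv. Math. 200 (2006).

\bibitem{Str} M.~Strzelecka, \emph{Estimates of norms of log-concave random matrices with dependent entries}, Electron. J. Probab. 24 (2019).

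\bibitem{T96} M.~Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. 6 (1996).

\bibitem{Tal} M.~Talagrand, \emph{Upper and Lower Bounds for Stochastic Processes}, Springer, 2014.

\end{thebibliography}

\end{document}
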